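\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title{The equation $x^2+y^3=z^p$: eliminating the CM twists for all $p\ge 11$}
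\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11D41; Secondary 11F80, 11G05, 11G18, 14G05}

\begin{abstract}
Freitas, Naskr\k{e}cki and Stoll showed that the Frey curve of a non-trivial
primitive solution of $x^2+y^3=z^p$ is $p$-congruent, up to twist, to one of seven
elliptic curves. Two of these have complex multiplication and come from the trivial
solutions. We prove, unconditionally and for every prime $p\ge11$, that these two
curves do not occur. The statement is false for $p=7$. It follows, for instance,
that there is no non-trivial primitive solution with $4\mid y$ or with $9\mid x$.

The proof is a Chabauty argument that is uniform in~$p$. Kolyvagin's method shows
that certain $2$-adic and $3$-adic double integrals on $X(p)\times X(p)$ vanish.
Theta series of the lattice~$A_4$ supply integrands whose leading terms do not
depend on~$p$.
\end{abstract}

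\maketitle

\section{Introduction}

We are concerned with the Generalized Fermat Equation
\begin{equation}\label{E:GFE}
  x^2+y^3=z^n .
\end{equation}
A solution $(a,b,c)\in\Z^3$ is called \emph{primitive} when $\gcd(a,b,c)=1$ and
\emph{non-trivial} when $abc\ne0$. For a prime exponent $p\ge11$, one expects
$(\pm3,-2,1)$ to be the only solutions with both properties. The exponent $6$ is
classical, and the exponents $7$, $8$, $9$, $10$ and~$15$ are settled in
\cite{PSS,Bruin1,Bruin2,Bruin3,Brown,Siksek,SS}. Freitas, Naskr\k{e}cki and
Stoll~\cite{FNS} solved the case $p=11$ under~GRH. For arbitrary $p\ge11$ they
proved that the Frey curve
\[ E_{(a,b,c)}\colon y^2=x^3+3bx-2a,\qquad j=12^3b^3/c^p, \]
of a non-trivial primitive solution has a quadratic twist whose $p$-torsion is
isomorphic to that of one of the curves
\[ 27a1,\quad 54a1,\quad 96a1,\quad 288a1,\quad 864a1,\quad 864b1,\quad 864c1 . \]
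They also found which of the associated twists $X_E^\pm(p)$ of $X(p)$ survive the
local conditions at $2$ and~$3$. Local arguments at other primes remove a few more
twists for special~$p$; see \cite{FK,FMS}.

The curves
\[ 27a1\colon y^2+y=x^3-7\qquad\text{and}\qquad 288a1\colon y^2=x^3+3x \]
have complex multiplication by $\Q(\sqrt{-3})$ and $\Q(i)$. They arise from trivial
solutions, so no local argument can remove them. When $p$ splits in the CM field,
they are dealt with in~\cite{FNS}, mainly by means of~\cite{BPR}. The inert case is
left open in \cite[Section~6]{FNS}, except for $p=11$. It would follow from a
determination of the rational points on $X_{\mathrm{ns}}^+(p)$, which has since
been achieved for $p=17$ in~\cite{BDMTV} and for $p=19,23,29,31$ in~\cite{BMV}.
For very large~$p$, Alp\"oge and a collaborator have just announced a proof of
Vojta's conjecture, together with an answer to Serre's uniformity question for
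$p>2^{2^{161}}$; see \cite[\S1.4]{Turcas}. Our main result covers the whole range
and uses none of this recent work.

\begin{theorem}\label{T:main}
Let $p\ge11$ be a prime and let $(a,b,c)$ be a non-trivial primitive solution of
$x^2+y^3=z^p$. Then no quadratic twist of $E_{(a,b,c)}$ has $p$-torsion isomorphic
to that of $27a1$ or~$288a1$. Hence the solution gives a rational point on one of
the twists in Table~\ref{Tab:twists}.
\end{theorem}

\begin{table}[htb]
\[ \begin{array}{|r||c|c|c|c|c|}\hline
 p\bmod24&54a1&96a1&864a1&864b1&864c1\\\hline
  1&+&+&+&+&+\\
  5&-&+&+\,-&+\,-&+\,-\\
  7&-&+&+&+&+\\
 11&+&+&+&+&+\\
 13& &-&+&+&+\\
 17&+& &+&+&+\\
 19&+&-&+\,-&+\,-&+\,-\\
 23& & &+&+&+\\\hline
\end{array} \]
\caption{The twists $X_E^\pm(p)$ that remain for $p\ge11$. The signs $+$ and $-$
refer to symplectic and anti-symplectic isomorphisms.}
\label{Tab:twists}
\end{table}

This solves the equation, for all $p\ge11$ at once, in several residue classes.

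\begin{corollary}\label{C:main}
For a prime $p\ge11$, the equation $x^2+y^3=z^p$ has no non-trivial primitive
solution $(a,b,c)$ that satisfies one of the following conditions.
\begin{enumerate}[\upshape(1)]
\item $4\mid b$.
\item $9\mid a$.
\item $a\equiv\pm4\bmod9$ and $3\mid b$.
\item $a\equiv\pm2\bmod9$ and $b\equiv1\bmod3$.
\end{enumerate}
\end{corollary}

The bound $p\ge11$ is optimal in both statements. The solution
$15312283^2+9262^3=113^7$ satisfies~(4), and its Frey curve belongs to~$288a1$.
We do not treat the five curves without complex multiplication. In particular,
the complete solution for $p=11$ still depends on~GRH.

Both statements are deduced from the following one, whose proof needs no computer.

\begin{theorem}\label{T:cong}
Let $(E,\ell)$ be $(27a1,3)$ or $(288a1,2)$, and let $p\ge11$ be a prime that is
inert in the CM field of~$E$. Let $E'/\Q$ be an elliptic curve such that
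$E'[p]\simeq E[p]$ as $G_\Q$-modules and $j(E')/12^3\in\Z_\ell$. Then $j(E')=j(E)$.
\end{theorem}

\subsection*{The global part}

Studnia~\cite{Studnia} determined the curves that are $23$-congruent to
$y^2=x^3-23$, in the spirit of Mazur's use of quotients of rank zero~\cite{Mazur}.
We work instead with pieces of the Jacobian that have rank one over the CM field.
Since that field is quadratic, this leaves room for Chabauty's method, as
in~\cite{Siksek}. The rank bound comes from Kolyvagin's method~\cite{Kolyvagin},
in the form for ring class characters due to Bertolini and Darmon~\cite{BD} and
Nekov\'a\v{r}~\cite{Nekovar}. It applies only where a certain CM divisor~$D$ has a
non-zero component, and we do not know where that is. We therefore use a relation
that is linear in~$D$, and so is trivially true on the other components. It says
that certain $2$-forms~$\Omega$ have $\ell$-adic integral zero over $D'\times D$,
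for every rational divisor~$D'$.

\subsection*{The local part}

The forms~$\Omega$ live on the modular diagonal quotient surfaces of~\cite{KS}.
Their first Taylor coefficients along the Hecke correspondence~$T_3$ are cusp forms
of level~$3$ that lie in one-dimensional spaces. Thus $p$ enters only through two
integers. We control these with the help of a theta block~\cite{GSZ}. This step
plays the role that the independence of Hecke operators plays in~\cite{Merel}.
What is left is one $3$-adic and one $2$-adic estimate, neither involving~$p$.

\subsection*{Notation}

Throughout, $p\ge11$ is prime, $\eps_p$ is the Legendre symbol modulo~$p$, and
$\ell\in\{2,3\}$. We fix an isomorphism $\C\simeq\C_\ell$. We write $v$ for the
valuation on~$\C_\ell$ with $v(\ell)=1$, and $W\subset\C_\ell$ for the ring of Witt
vectors of~$\overline{\F}_\ell$. On the upper half plane, $e(\tau)=e^{2\pi i\tau}$,
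$q=e(\tau)$, and a dot denotes $q\,d/dq$. References to~\cite{FNS} follow the
version of June 2019.

\section{Invariant $2$-forms on the square of the modular curve}\label{S:forms}

Let $V=\F_p^2$. Let $X$ be the compactified coarse moduli scheme of pairs
$Q=(A,\phi)$, where $A$ is an elliptic curve and $\phi\colon A[p]\to V$ is an
isomorphism, taken up to scalars. It is smooth and proper over $\Z[1/p]$, and over
$W$ it consists of two copies of~$X(p)$; see~\cite{KM}. The group $G=\PGL(V)$ acts
on~$X$ by composition with~$\phi$. If $B\subset A$ is a subgroup of order prime
to~$p$, then $Q/B$ denotes $A/B$ with the level structure transported by the
isogeny. The Hecke operators $T_nQ=\sum_{\#B=n}Q/B$, for $p\nmid n$, commute
with~$G$. We put $J=\operatorname{Pic}^0(X_\Q)$.

\begin{lemma}\label{L:decomp}
The decomposition into Hecke eigenspaces has the form
$H^0(X_\C,\Omega^1)=\bigoplus_f\pi_f$, where $f$ runs through the newforms of
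weight~$2$ on $\Gamma_0(p)$ and $\Gamma_0(p^2)$. Moreover:
\begin{enumerate}[\upshape(1)]
\item $\pi_f$ is an irreducible self-dual representation of~$G$.
\item Each non-trivial character of a subgroup of order~$p$, and each character of
a non-split Cartan subgroup $C\subset G$, occurs at most once in~$\pi_f$.
\item If $p\equiv3\bmod4$ and $f=f\otimes\eps_p$, then the characters of~$C$ of
order~$4$ do not occur in~$\pi_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is standard; see \cite[\S\S6, 11, 14]{BH} for the representation theory.
By multiplicity one, an eigenspace is the space of vectors fixed by the principal
congruence subgroup of level~$p$ in a representation of $\PGL_2(\Q_p)$. This space
is non-zero exactly when the conductor divides~$p^2$. It is irreducible unless the
representation is unramified up to a quadratic twist, which is excluded by
$S_2(\SL_2(\Z))=0$. The rest of (1) and~(2) is read off from the character table
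of~$G$. In~(3) we have $\pi_f\simeq\pi_f\otimes(\eps_p\circ\det)$. For
$p\equiv3\bmod4$ this forces $\pi_f$ to be the cuspidal representation attached to
a character $\theta$ of~$C$ of order~$4$, and its restriction to~$C$ omits
$\theta^{\pm1}$.
\end{proof}

\subsection{Fourier expansions and integrality}

Let $[\tau]\in X(\C)$ be the curve $\C^\times/q^\Z$ with the level structure that
sends $e(1/p)$ and $e(\tau/p)$ to the standard basis. Put
$\delta_n=\left(\begin{smallmatrix}1&0\\0&n\end{smallmatrix}\right)$ and
$u=\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$. Then
\begin{equation}\label{E:hecke}
 u\,\delta_n[\tau]=\delta_n[\tau+n],\qquad
 T_n[\tau]=\sum_{ad=n}\ \sum_{k\bmod d}\delta_{a/d}\Bigl[\frac{a\tau+pk}{d}\Bigr],
 \qquad [\tau]/\mu_3=\delta_3[3\tau].
\end{equation}
Write $z=e(\tau/p)$ and $z'=e(\tau'/p)$. A holomorphic $2$-form $\Omega$ on
$X\times X$ pulls back under $(\tau,\tau')\mapsto([\tau],\delta_n[\tau'])$ to
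\[ \sum_{m,m'\ge1}A_n(m,m')\,z^{m-1}z'^{\,m'-1}\,dz\,dz' . \]
If $\Omega$ is invariant under the diagonal action of~$G$, then $A_n(m,m')=0$ unless
$p\mid m+nm'$. We regard $2$-forms as tensors of two differentials, and
`symmetric' refers to the tensor.

\begin{proposition}\label{P:kernel}
Let $g=\sum b_nq^n\in S_2(\Gamma_0(p^2))$ have integral coefficients. There is a
symmetric form $\Omega_g\in\bigoplus_f(\pi_f\otimes\pi_f)^G$ with
\begin{equation}\label{E:coeff}
 A_n(m,m')=\sum_{d\mid\gcd(m,m')}d\,b_{mm'/d^2}
 \qquad\text{whenever $p\nmid mm'$ and $p\mid m+nm'$.}
\end{equation}
It extends to a regular $2$-form on $X_W\times X_W$.
\end{proposition}

\begin{proof}
For a differential~$\omega$, let $w_m(\omega)$ be the coefficient of $z^{m-1}dz$ in
its pull-back under $\tau\mapsto[\tau]$. By~\eqref{E:hecke}, we have
$w_m=a_m(f)\,w_1\delta_m^*$ on~$\pi_f$ when $p\nmid m$. The functional $w_1$ is not
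zero on~$\pi_f$. Otherwise $u$, and hence $\PSL_2(\F_p)$, would act trivially
on~$\pi_f$, whereas $X(1)$ has genus~$0$. So $w_1$ and $w_1\delta_{-1}^*$ span two
eigenspaces of~$u$ with inverse eigenvalues. A non-zero invariant tensor pairs
these lines non-trivially, and we can choose $\Omega_f\in(\pi_f\otimes\pi_f)^G$ with
$(w_1\otimes w_1\delta_{-1}^*)\Omega_f=1$. By invariance under~$\delta_{-1}$, its
transpose satisfies the same condition, so $\Omega_f$ is symmetric. For $m,m'$ as
in~\eqref{E:coeff}, its coefficient is
\[ a_m(f)a_{m'}(f)\,(w_1\delta_m^*\otimes w_1\delta_{nm'}^*)\Omega_f
   =a_m(f)a_{m'}(f). \]
Write $b_n=\sum_fc_fa_n(f)$ for $p\nmid n$. Then $\Omega_g=\sum_fc_f\Omega_f$
satisfies~\eqref{E:coeff}.

Let $H=H^0(X_W,\Omega^1)$. The coefficients $A_n(m,m')$ with $p\nmid mm'$ are
$W$-valued linear forms on $(H\otimes H)^G$, and they take integral values
on~$\Omega_g$. So it suffices to show that they have no common non-trivial zero
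modulo~$\ell$. Such a zero involves only exponents $m$ divisible by~$p$. By the
$q$-expansion principle it is invariant under $(u,1)$, and by conjugation under
$\PSL_2(\F_p)\times1$. But an invariant element of $H/\ell H$ is a Katz cusp form of
level~$1$ and weight~$2$. It vanishes, since its quotient by~$\Delta$ has negative
weight.
\end{proof}

\subsection{The expansion along $T_3$}

For $g$ as above we define the \emph{moments}
\[ M_k(g)=\sum_{0<m<p/3}\binom mk\,b_{m(p-3m)}\in\Z . \]
We have $S_4(\Gamma_0(3))=0$, while $S_6(\Gamma_0(3))$ and $S_8(\Gamma_0(3))$ have
dimension one. Let $f_6=\eta(\tau)^6\eta(3\tau)^6$ and $f_8$ be their normalized
generators.

\begin{lemma}\label{L:taylor}
Write the pull-back of $\Omega_g$ under $(\tau,\sigma)\mapsto([\tau],[\sigma]/\mu_3)$
as $\calG(\tau,\sigma)(2\pi i)^2d\tau\,d\sigma$, and let
$\partial=(2\pi i)^{-1}\partial/\partial\sigma$. Along $\sigma=\tau$ we have
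\[ \calG=0,\qquad \partial\calG=\frac{9}{p^3}M_1(g)f_6,\qquad\text{and}\qquad
   \tfrac12\partial^2\calG=\frac{27}{p^4}M_2(g)f_8\quad\text{if $M_1(g)=0$.} \]
\end{lemma}

\begin{proof}
We have
\[ \calG=\frac3{p^2}\sum_{p\mid m+3m'}A_3(m,m')\,e\Bigl(\frac{m\tau+3m'\sigma}p\Bigr). \]
Since $\Omega_g$ is $G$-invariant, $\calG$ has weight $(2,2)$ for the diagonal action
of~$\Gamma_0(3)$. So if the lower derivatives vanish along $\sigma=\tau$, then
$\partial^k\calG(\tau,\tau)$ has weight $4+2k$. It is a cusp form, because
$\Omega_g$ is holomorphic at every pair of cusps. If $m+3m'=p$, then $m$ and $m'$
are coprime. Hence the coefficient of~$q$ is
$3p^{-2}\sum_{m'}(3m'/p)^kb_{m'(p-3m')}$. Take $k=0,1,2$ in turn.
\end{proof}

When written in algebraic coordinates, these formulas become identities between
functions on a modular curve. By $G$-invariance they hold on all of its components,
and we will evaluate them at $\C_\ell$-points.

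\section{Cusp forms with prescribed moments}\label{S:theta}

Let $A_4=\{\xi\in\Z^5:\sum\xi_i=0\}$, and write $\xi^2=\xi\cdot\xi$. If the
coordinates of~$\xi$ are a permutation of $(2,1,0,-1,-2)$ modulo~$5$, we let
$\epsilon(\xi)$ be the sign of that permutation. Otherwise we put $\epsilon(\xi)=0$.
Note that $\epsilon(-\xi)=\epsilon(\xi)$, and that $10\mid\xi^2$ if
$\epsilon(\xi)\ne0$.

\begin{lemma}\label{L:sign}
Let $\xi,\xi'\in A_4$ satisfy $\xi^2\equiv\xi'^2\equiv0$ and
$\xi\cdot\xi'\equiv\pm1\bmod5$. Then $\epsilon(\xi)\epsilon(\xi')=-1$.
\end{lemma}

\begin{proof}
The quotient of $A_4/5A_4$ by its radical $\F_5(1,\dots,1)$ is a non-degenerate
ternary space, so it has $24$ non-zero isotropic vectors. Their $120$ lifts are
exactly the vectors with distinct coordinates. Hence $\xi'_i\equiv\pi(\xi_i)$ for a
permutation $\pi$ of~$\F_5$, and $\xi\cdot\xi'\equiv\sum_ss\,\pi(s)$. This sum
vanishes for the $20$ affine permutations. The other $100$ are
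$s\mapsto\alpha(s+\beta)^3+\gamma$, and for these it equals~$-\alpha$. So
$\alpha=\pm1$. Translations and negation are even and cubing is a transposition,
so $\pi$ is odd.
\end{proof}

\begin{lemma}\label{L:theta}
For $x\in A_4\setminus pA_4$, the series
$g_x=\frac12\sum_{\xi\in\Z x+pA_4}\epsilon(\xi)q^{\xi^2/10}$ has integral
coefficients and lies in $S_2(\Gamma_0(p^2))$.
\end{lemma}

\begin{proof}
Macdonald's identity~\cite{Macdonald} for~$A_4$ reads
\[ \Theta(\tau,z):=\sum_{\xi\in A_4}\epsilon(\xi)\,q^{\xi^2/10}e(\xi\cdot z)
   =\eta(\tau)^{-6}\prod_{i<j}\vartheta(\tau,z_i-z_j), \]
where $\vartheta$ is Jacobi's odd theta function. So $\Theta$ is a Jacobi form of
weight~$2$ and trivial character, with index form $\frac52z^2$; see~\cite{GSZ}.
For $a,b\in p^{-1}A_4$ put
$\Theta_{a,b}=e\bigl(\frac52(a^2\tau+a\cdot b)\bigr)\Theta(\tau,a\tau+b)$.
The transformation laws give $\Theta_{a,b}|_2\gamma=\Theta_{(a,b)\gamma}$ for
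$\gamma\in\SL_2(\Z)$. They also give $\Theta_{0,b}|_2\gamma=\Theta_{0,db}$ if
$\gamma\in\Gamma_0(p^2)$ has lower right entry~$d$. The exponents of~$q$ in
$\Theta_{a,b}$ are $(\xi+5a)^2/10$ with $\epsilon(\xi)\ne0$, and these are positive
because $p\xi\notin5A_4$. Finally, $2g_x$ is the average of $\Theta_{0,b}$ over the
$b\in p^{-1}A_4/A_4$ with $b\cdot x\in\Z$.
\end{proof}

\begin{lemma}\label{L:row}
Let $d\in\Z$ and $k=5d+6-p$. Suppose that $8(p-3)-k^2=R^2+S^2+5T^2$ with
$R,S,T\in\Z$. Then there is $g\in S_2(\Gamma_0(p^2))$ with integral coefficients
such that $M_1(g)=d$ and $M_2(g)=d(d+1)/2$.
\end{lemma}

\begin{proof}
The integers $k,R,S,T$ have the same parity. If they are even, then their sum is
divisible by~$4$. If they are odd, we arrange this by choosing the sign of~$S$. Then
\[ x=\tfrac14(T+k+R+S,\;T+k-R-S,\;T-k+R-S,\;T-k-R+S,\;-4T) \]
and $y=x+(1,1,-1,-1,0)$ lie in~$A_4$, and
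\[ x^2=2(p-3),\qquad x\cdot y=p+5d,\qquad y^2=10(d+1). \]
Let $A_4^\vee$ be the dual lattice and put $w=y/5\notin A_4^\vee$. The lattice
$A_4^\vee+\Z w$, with five times the standard inner product, is even of
determinant~$5$. It is therefore isometric to~$A_4$~\cite{CS}. Renaming the images
of $x$ and~$w$, we obtain $x,w\in A_4$ with
\[ x^2=10(p-3),\qquad x\cdot w=p+5d,\qquad w^2=2(d+1). \]

Call a pair $(m,\xi)\in\Z\times A_4$ \emph{relevant} if
\[ \xi^2=10m(p-3m),\qquad \xi\equiv mx\bmod p,\qquad \epsilon(\xi)\ne0 . \]
This forces $0<m<p/3$. A vector of $\Z x+pA_4$ of norm $10m(p-3m)$ is congruent
to~$\pm mx$. So the coefficient $b_{m(p-3m)}$ of~$g_x$ is the sum of $\epsilon(\xi)$
over the relevant pairs $(m,\xi)$. Put $x^*=(d+1)x-pw$. A direct computation gives
$x^{*2}=10(d+1)(p-3d-3)$ and $x\cdot x^*\equiv-p^2\bmod5$. By Lemma~\ref{L:sign},
$(1,x)$ and $(d+1,x^*)$ are relevant and have opposite signs.

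It remains to see that there is no third relevant pair; then $g=\pm g_x$ works.
Equip $(A_4\otimes\Q)\oplus\Q$ with the form $\xi^2+30t^2$, and attach to a relevant
pair the vector $(\xi,m-p/6)$. Its norm is $5p^2/6$. Two such vectors are
$p$-integral, and modulo~$p$ one is a unit multiple of the other. So their inner
product is divisible by~$p^2$. For two distinct pairs, the even integer
\[ N=(\xi-\xi')^2+30(m-m')^2 \]
is therefore divisible by~$p^2$. As $0<N\le10p^2/3$, we get $N=2p^2$, whence
$\xi\cdot\xi'\equiv-p^2\bmod5$. By Lemma~\ref{L:sign}, any two distinct relevant
pairs have opposite signs. So there are at most two.
\end{proof}

The next statement is the reason for the bound $p\ge11$.

\begin{proposition}\label{P:moments}
Consider the forms in $S_2(\Gamma_0(p^2))$ with integral coefficients.
\begin{enumerate}[\upshape(1)]
\item There is one with $3\nmid M_1$.
\item If $p\equiv3\bmod4$, there is one with $M_1$ odd, and there is one with
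$M_1=0$ and $M_2$ odd.
\end{enumerate}
\end{proposition}

\begin{proof}
The form $R^2+S^2+5T^2$ represents every positive integer that is not of the shape
$4^r(8s+3)$~\cite{Dickson}. There are two odd integers $k\equiv6-p\bmod5$ with
$|k|\le9$; for $p=11$ and $p=13$ they are $\pm5$ and $3,-7$. For both of them,
$8(p-3)-k^2$ is positive and congruent to $7$ modulo~$8$. So Lemma~\ref{L:row}
applies to two consecutive even values of~$d$. One of these is prime to~$3$, which
proves~(1). One of them, say~$d_2$, is congruent to $2$ modulo~$4$.

Let $p\equiv3\bmod4$. If $p\ge19$, choose $k\equiv6-p\bmod5$ with $k\equiv2\bmod4$
and $|k|\le10$. Then $8(p-3)-k^2$ is positive and of the shape $4(8s+7)$. If $p=11$,
take $k=0$. In both cases Lemma~\ref{L:row} applies, with an odd value $d=d_1$.
Let $g_1$ and $g_2$ belong to $d_1$ and~$d_2$. Then $M_1(g_1)$ is odd, and
$d_1g_2-d_2g_1$ has $M_1=0$ and $M_2=d_1d_2(d_2-d_1)/2$, which is odd.
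\end{proof}

\section{A relation coming from CM points}\label{S:global}

From now on, $E$, $\ell$ and~$p$ are as in Theorem~\ref{T:cong}. Let $K$ be the CM
field, $\eps_K$ its quadratic character and $\kappa$ complex conjugation. We
identify $V$ with $E[p]$, which gives $\rho\colon G_\Q\to G$. The image $C$ of
$(\calO_K/p)^\times$ in~$G$ is a non-split Cartan subgroup. We have $\rho(G_K)=C$,
because $E$ has good supersingular reduction at~$p$, and $\rho(\kappa)$ acts on~$C$
by inversion. Let $L$ be the field cut out by~$\rho$; we identify $\Gal(L/K)$
with~$C$. Let $\mu\subset C$ be the image of~$\calO_K^\times$. It has order $3$ or~$2$.

We define the twisted Galois action on~$X$ by $\sigma*Q=\rho(\sigma)\sigma(Q)$, and
call a point or divisor \emph{$*$-rational} if this action fixes it. An isomorphism
$E'[p]\simeq E[p]$ of $G_\Q$-modules gives a $*$-rational point. For
$P_0=(E,\mathrm{id})$ and $\zeta\in\mu$ we have
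\[ \sigma*(P_0/B)=P_0/\sigma B\qquad\text{and}\qquad\zeta(P_0/B)=P_0/\zeta B . \]

We now define the divisor~$D$. On $27a1$, the subgroups of order~$3$ are given by
the $x$-coordinates $0$, $3$, $3\zeta_3$ and~$3\zeta_3^2$. If $B$ and $B'$ are the
last two, we put
\[ D=P_0/B-P_0/B' . \]
On $288a1$, we give the two subgroups $B_2$ of order~$2$ with $x=\pm\sqrt{-3}$ the
sign~$\pm$. We give the four subgroups $B_3$ of order~$3$, for which
$x^2=-3\pm2\sqrt3$, the sign~$\pm$ as well. We put
\[ D=\sum_{B_2,B_3}\operatorname{sgn}(B_2)\operatorname{sgn}(B_3)\,P_0/(B_2+B_3). \]
In both cases $D$ has degree zero on each component of~$X$, and
\begin{equation}\label{E:D}
 \sigma*D=\eps_K(\sigma)D\quad\text{for $\sigma\in G_\Q$},\qquad
 \sum_{\zeta\in\mu}\zeta D=0 .
\end{equation}
In particular, $D$ defines a point of $J(L)$.

\subsection{Kolyvagin's method}

Let $f$ be as in Lemma~\ref{L:decomp}. Let $A/\Q$ be the abelian variety attached
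to~$f$, chosen so that the ring of integers $\calO_f$ of the coefficient field acts
on it. Put $N_f=A(L)\otimes_{\calO_f}\C$. The set
$\calH=\{\varphi(D):\varphi\in\Hom_\Q(J,A)\}$ is an $\calO_f[C]$-submodule of~$A(L)$.

When $f$ has no complex multiplication, the next result is a case of
\cite[Theorem~3.2]{Nekovar}. We also need it for forms with complex multiplication
by $\Q(\sqrt{-p})\subset L$. So we include a proof, modelled on~\cite{Gross,BD}.

\begin{proposition}\label{P:koly}
Let $\chi$ be a character of~$C$. Assume that $\chi^4\ne1$, or that $\chi$ has
order~$4$ and $f\ne f\otimes\eps_p$. If some element of~$\calH$ has a non-zero
component in the eigenspace $N_f^\chi$, then $\dim N_f^\chi=1$.
\end{proposition}

\begin{proof}
Suppose that $\dim N_f^\chi\ge2$. Take a large prime~$r$ that splits completely in
the field of values of~$\chi$ and in the Hilbert class field of the coefficient
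field of~$f$. Fix a place above~$r$. It gives a principal prime $(\lambda)$
of~$\calO_f$ with residue field~$\F_r$, and lets us view $\chi$ as $\F_r$-valued.
As $r$ is large, there are $x\in\calH$ and $x'\in A(L)$ whose classes modulo~$\lambda$
are independent $\chi$-eigenvectors. Then $\kappa x$ and $\kappa x'$ give
independent $\chi^{-1}$-eigenvectors. Put $T=A[\lambda]$ and $M=L(T)$. The Weil
pairing of a fixed polarization is non-degenerate on~$T$.

\emph{Choice of an auxiliary prime.}
For large~$r$, the $G_\Q$-module $T$ is absolutely irreducible
\cite[Theorem~2.1]{Ribet}, and $T\not\simeq T\otimes\eps_p$ if
$f\ne f\otimes\eps_p$. Both facts persist over~$K$, since these modules are
unramified at~$\ell$ and $K$ is not. It follows that $T\otimes\chi$ and
$T\otimes\chi^{-1}$ are non-isomorphic $G_K$-modules: either their determinants
differ, or $\chi^2=\eps_p$ on~$G_K$. The group $\Gal(M/L)$ acts semisimply on~$T$,
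so it has order prime to~$r$ or contains $\SL_2(\F_r)$. In both cases
$H^1(M/L,T)=0$. Thus the Kummer map
\[ A(L)/\lambda A(L)\to\Hom(G_M,T),\qquad
   y\mapsto[y],\quad [y](h)=(h-1)(y/\lambda), \]
is injective. By Schur's lemma, the $G_K$-equivariant map
\[ ([x],[x'],[\kappa x],[\kappa x'])\colon
   G_M\to(T\otimes\chi^{-1})^2\oplus(T\otimes\chi)^2 \]
is then surjective. Choose $h\in G_M$ such that $t=[x](h)$ and $t'=[x'](h)$ form a
basis of~$T$, and $[\kappa x](h)=[\kappa x'](h)=0$.

In the rest of this proof, $q$ denotes a prime. By Chebotarev's theorem there are a
large prime~$q$ and a place $\mathfrak q$ above it whose Frobenius element $\Fr$
agrees with $\kappa h$ on $M(\lambda^{-1}A(L))$. Then $q$ is inert in~$K$, the ideal
$q\calO_K$ splits completely in~$M$, and $\lambda$ divides $q+1$ and $a_q=a_q(f)$.
From $\Fr^2=(\kappa h\kappa)h$ we get
\begin{equation}\label{E:cheb}
 [x](\Fr^2)=t,\qquad[\kappa x'](\Fr^2)=\kappa t' .
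\end{equation}

\emph{The cohomology class.}
Let $B_q\subset E$ be a subgroup of order~$q$, and let $K_q/K$ be its field of
definition. This extension is cyclic of degree $q+1$ and totally ramified at~$q$.
Its other ramification indices divide~$24$. Put $L_q=LK_q$, and let $\sigma$
generate $\Gal(L_q/L)$. Replacing each $P_0/B$ in~$D$ by $P_0/(B+B_q)$ gives a
divisor~$D_q$. Write $x=\varphi(D)$ and put $x_q=\varphi(D_q)\in A(L_q)$. The trace
of $D_q$ to~$L$ is $T_qD$, so the trace of $x_q$ is~$a_qx$. Since $E$ is
supersingular at~$q$, the $q$-isogenies reduce to Frobenius, and so
$x_q\equiv\Fr x\bmod\mathfrak q$. The point
\[ y=\frac{q+1}\lambda\,x_q-\frac{a_q}\lambda\,x \]
has trace zero, and $\lambda y\in(\sigma-1)A(L_q)$. So $\sigma\mapsto y$ defines a
class $\xi\in H^1(L,A)[\lambda]$.

At a finite place not above~$q$, the class $\xi$ is split by an unramified
extension. It is therefore trivial there, since $r$ is prime to the orders of the
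component groups of~$A/L$; see \cite[I.3.8]{Milne}. At~$\mathfrak q$, it corresponds
to the homomorphism from inertia to~$T$ that sends $\sigma$ to the
reduction~$\bar y$. The relation $a_q=\Fr+q\Fr^{-1}$ gives
\[ \bar y=q\Fr^{-1}(\Fr^2-1)(\bar x/\lambda)=-\kappa\,[x](\Fr^2). \]

\emph{Reciprocity.}
Up to a unit, the local Tate pairing of $\kappa x'$ and $\xi$ at~$\mathfrak q$ is
the Weil pairing of $[\kappa x'](\Fr^2)$ and~$\bar y$; see \cite[\S7]{Gross}.
By~\eqref{E:cheb} it is non-zero. An element $\gamma\in C=\Gal(L_q/K_q)$ turns $\xi$
into the class attached to $\gamma x=\varphi(\gamma^{-1}D)$. By the formula
for~$\bar y$, this multiplies its restriction at~$\mathfrak q$ by~$\chi(\gamma)$. It
multiplies the class of $\kappa x'$ by~$\chi(\gamma)^{-1}$. So the local pairings at
the $p+1$ places of~$L$ above~$q$ are equal. Their sum is non-zero as $r\nmid p+1$,
and this contradicts global reciprocity.
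\end{proof}

\subsection{The relation}

Let $\Omega=\sum\omega_k\otimes\omega_k'$ be a $2$-form on $X\times X$. For divisors
$D_1,D_2$ of degree zero on each component, we put
\[ \langle D_1,D_2\rangle_\Omega=\sum_k\int_{D_1}\omega_k\int_{D_2}\omega_k'\in\C_\ell, \]
where the integrals are given by the $\ell$-adic logarithm of~$J$. For a divisor
supported in one residue disk, they are computed by integrating power series term
by term.

\begin{theorem}\label{T:relation}
Let $D'$ be a $*$-rational divisor of degree zero on each component of~$X$. Then
$\langle D',D\rangle_\Omega=0$ for every linear combination $\Omega$ of the
forms~$\Omega_g$.
\end{theorem}

\begin{proof}
The variety $J$ is isogenous over~$\Q$ to a product of the abelian varieties attached
to the forms~$f$. Comparing with the tangent space, we get
$J(L)\otimes\C=\bigoplus_f\pi_f\otimes N_f$, where $G$ acts on the first factor and
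the Galois group on the second. Let $D_{f,\chi}$ and $D'_{f,\chi}$ be the components
of $D$ and $D'$ in $\pi_f^\chi\otimes N_f$. Both divisors are fixed by the twisted
action of~$G_K$, so these components lie in $\pi_f^\chi\otimes N_f^{\chi^{-1}}$. The
pairing is symmetric, and it pairs the index $(f,\chi)$ only with $(f,\chi^{-1})$.
The twisted action of~$\kappa$ sends $D'_{f,\chi}$ to $D'_{f,\chi^{-1}}$ and
$D_{f,\chi}$ to $-D_{f,\chi^{-1}}$.

Suppose that $D_{f,\chi}\ne0$. By~\eqref{E:D}, $\chi$ is non-trivial on~$\mu$. So its
order is divisible by~$3$ if $E=27a1$. It is divisible by~$4$ if $E=288a1$, since
$i=(1+i)^2$ in~$C$. Lemma~\ref{L:decomp} and Proposition~\ref{P:koly} now show that
$\pi_f^\chi\otimes N_f^{\chi^{-1}}$ is a line. Thus $D'_{f,\chi}=\alpha D_{f,\chi}$
for some scalar~$\alpha$, and then $D'_{f,\chi^{-1}}=-\alpha D_{f,\chi^{-1}}$. By
symmetry, the contributions of $\chi$ and $\chi^{-1}$ to
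$\langle D',D\rangle_\Omega$ cancel.
\end{proof}

\section{The supersingular residue disks}\label{S:disks}

Let $E'$ be as in Theorem~\ref{T:cong}, and let $P$ be the associated $*$-rational
point. Over $\overline{\F}_\ell$ there is just one supersingular elliptic
curve~$\overline E$, and it has $j=0$. So $P$ and $P_0$ reduce to supersingular
points, and $G$ permutes these points transitively. The stabilizer of the reduction
of~$P_0$ is $\Gamma=\Aut(\overline E)/\{\pm1\}$. This group is $S_3$ for $\ell=3$ and
the alternating group on four letters for $\ell=2$.

A supersingular residue disk of~$X$ is the deformation space of~$\overline E$. Put
$N=6/\ell$. The choice of a level~$N$ structure on~$\overline E$ identifies the disk,
over~$W$, with the supersingular disk of~$X(N)$. It identifies the stabilizer of the
disk with $\PSL_2(\F_N)$.

Let $\varpi=\sqrt{-3}$ if $\ell=3$ and $\varpi=1+i$ if $\ell=2$. We view $\varpi$
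in~$C$, where $\varpi^2\in\mu$. Let $\D_0$ be the disk of~$P_0$, and let $\D_1$ be the
disk of $P_1=\varpi P_0=P_0/E[\varpi]$. Every $\ell$-isogeny on~$\D_0$ reduces to
Frobenius, so $T_\ell$ takes points of~$\D_0$ to divisors on~$\D_1$.

\begin{lemma}\label{L:disk}
Both disks have stabilizer~$\Gamma$, and $P\in\D_0\cup\D_1$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the image under~$\rho$ of the inertia group at~$\ell$. It fixes the
reduction of every $*$-rational point. By \cite[Section~3]{FNS}, inertia acts on
$E[p]$ through the dicyclic group of order~$12$ if $\ell=3$, and through the
quaternion group if $\ell=2$. So $\Gamma'=\Gamma$ in the first case, and $\Gamma'$ is
the Klein four-group in~$\Gamma$ in the second. If $g\D_0$ contains a $*$-rational
point, then $g^{-1}\Gamma'g\subset\Gamma$, so $g$ normalizes~$\Gamma'$. The normalizer
contains $\Gamma$ with index~$2$, by \cite[Lemmas 4.3 and~4.4]{FNS}. It
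contains~$\varpi$, since $P_1$ is $*$-rational. Finally $\varpi\notin\Gamma$, because
$\varpi$ and $\mu$ generate a cyclic group of order $6$, respectively~$4$.
\end{proof}

\section{Ruling out the curve $27a1$}\label{S:27}

Let $(E,\ell)=(27a1,3)$. Here $\varpi$ has order~$2$ and commutes with $\rho(G_\Q)$.
Replacing $P$ by $\varpi P$ if necessary, we may assume that $P\in\D_0$.

\subsection{The integrand}

We use the coordinate $t=2\lambda-1$ on~$X(2)$, where $\lambda$ is Legendre's
function. The supersingular disk is $v(t)>0$, and
\[ j=\frac{64(t^2+3)^3}{(1-t^2)^2},\qquad \dot t^{\,6}=(1-t^2)^4\Delta . \]
The group $\Gamma$ is generated by $t\mapsto-t$ and $\zeta\colon t\mapsto(t-3)/(t+1)$,
and $\mu=\langle\zeta\rangle$. The point $P_0$ has a coordinate $t_0$ with
$t_0^2=-3$. The hypothesis on $j(E')$ says that $v(t(P))\ge1/2$.

On~$\D_1$ we take the level~$2$ structure transported by Frobenius, and we call the
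coordinate~$s$. The classical modular equation of degree~$3$ \cite[Chapter~4]{BB}
shows that $T_3$ is given on $\D_0\times\D_1$ by the vanishing of
\[ \Phi(t,s)=(t-s)^4-64(1-t^2)(1-s^2)(3+ts). \]
We have $\Phi(t_0,s)=(s-t_0)\bigl((s-t_0)^3-256\,t_0(1-s^2)\bigr)$. The root $t_0$
is~$P_1$. The other three roots have valuation $1/6$ and form an orbit under~$\zeta$.
So $D=(s_1)-(s_2)$ for two of them. Since $\zeta(s)-s=-(s^2+3)/(s+1)$, we have
$v(s_1-s_2)=1/3$.

\begin{lemma}\label{L:form3}
There is a multiple $\Omega$ of some $\Omega_g$ whose expansion on
$\D_0\times\D_1$ is
\[ F(t,s)\,dt\,ds=\frac{\Phi(t,s)\,U(t,s)}{(1-t^2)^2(1-s^2)^2}\,dt\,ds, \]
where $U\in W[\![t,s]\!]$ satisfies $U(0,s)\in1+(3s^2,s^6)$ and
$\partial_tU(0,s)\in(3,s^3)$.
\end{lemma}

\begin{proof}
Take $g$ with $3\nmid M_1(g)$, and expand $\Omega_g$ as $F\,dt\,ds$. Then
$F\in W[\![t,s]\!]$ by Proposition~\ref{P:kernel}, and $F$ vanishes on $\Phi=0$ by
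Lemma~\ref{L:taylor}. Weierstrass division by~$\Phi$ gives the stated shape with
$U\in W[\![t,s]\!]$. Along~$T_3$, Lemma~\ref{L:taylor} also gives
$\partial_sF=p^{-3}M_1(g)f_6(\tau)/\bigl(\dot t(\tau)\,\dot t(3\tau)^2\bigr)$, so
\[ (\partial_sF)^{12}=\frac{p^{-36}M_1(g)^{12}}{(1-t^2)^8(1-s^2)^{16}}\cdot
   \frac{\Delta(\tau)}{\Delta(3\tau)} . \]
At $(P_0,P_1)$ the isogeny is multiplication by~$\sqrt{-3}$, so
$\Delta(\tau)/\Delta(3\tau)=3^6$ there. Hence $v(\partial_sF(t_0,t_0))=1/2$. Since
$\partial_s\Phi(t_0,t_0)=-2^{10}t_0$, the series $U$ is a unit. We scale so that
$U(0,0)=1$.

One checks by substitution that $\Phi\,dt\,ds/\bigl((1-t^2)(1-s^2)\bigr)^2$ is
invariant under the diagonal action of~$\Gamma$. So $U$ is invariant. In particular,
$U(0,s)$ is even and $\partial_tU(0,s)$ is odd. Modulo~$3$ we have
$\zeta(t)=t+O(t^2)$, so both series are $\zeta$-invariant modulo~$3$. Their
reductions are therefore power series in
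$s\cdot\zeta(s)\cdot\zeta^2(s)\equiv s^3/(1-s^2)$. The claims follow.
\end{proof}

\subsection{The integral}

Put $e_n=\int_Ds^{n-1}ds=(s_1^n-s_2^n)/n$. We have
\[ e_{3n}=e_n\bigl((s_1s_2)^n+n^2e_n^2/3\bigr),\qquad
   v(e_{kn})\ge v(e_n)+(k-1)n/6\quad\text{for $3\nmid k$.} \]
Starting from $v(e_1)=1/3$, we find $v(e_3)=0$, $v(e_9)\ge1$ and $v(e_{3^k})\ge4$ for
$k\ge3$. Therefore
\begin{equation}\label{E:e3}
 v(e_n)\ge0\ \text{ for all $n$},\qquad v(e_n)\ge1\ \text{ for $n\ge7$},\qquad
 v(e_n)>1\ \text{ for $n\ge10$.}
\end{equation}
Write $\int_DF(t,s)\,ds=\sum_{m\ge1}c_mt^{m-1}$. Then $v(c_m)\ge0$ for all~$m$.

\begin{lemma}\label{L:c12}
We have $v(c_1)>1$ and $v(c_2)=1/2$.
\end{lemma}

\begin{proof}
We have $\Phi\equiv s^4-ts\bmod(3,t^2)$. By Lemma~\ref{L:form3}, this gives
$\partial_tF(0,s)\equiv-s/(1-s^2)^2\bmod(3,s^7)$. So by~\eqref{E:e3},
\[ c_2\equiv-\frac{(s_1-s_2)(s_1+s_2)}{2(1-s_1^2)(1-s_2^2)}\bmod3, \]
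which has valuation $\frac13+\frac16=\frac12$.

Next, $\Phi(0,s)=s^4-192(1-s^2)$ lies in $(3,s^4)$. So replacing $U$ by~$1$ changes
$F(0,s)$ by an element of $(9,3s^6,s^{10})$, whose integral has valuation greater
than~$1$. We are left with
\[ \frac{s^4-192(1-s^2)}{(1-s^2)^2}\,ds=\frac{15}{16}\,ds
   +\frac1{16}\,d\Bigl(s+\frac{8s}{1-s^2}\Bigr)-\frac{9\cdot43}2\,\frac{ds}{1-s^2}. \]
The integral of the first term has valuation $4/3$. That of the second is zero,
because $s+8s/(1-s^2)=s+\zeta(s)+\zeta^2(s)$ is $\zeta$-invariant. That of the third
has valuation at least~$2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cong} for $27a1$]
For $v(T)\ge0$, let $Q_T\in\D_0$ be the point with $t=t_0T$, and put
\[ H(T)=\langle Q_T-P_0,D\rangle_\Omega=\sum_{m\ge1}h_m(T^m-1),\qquad
   h_m=\frac{c_mt_0^m}m . \]
The points $Q_1=P_0$ and $Q_{-1}$ are fixed by~$\mu$. So the invariance of~$\Omega$
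and~\eqref{E:D} give $H(\pm1)=0$. By Lemma~\ref{L:c12}, $v(h_1)>3/2$ and
$v(h_2)=3/2$. For $m\ge4$ we have $v(h_m)\ge m/2-v(m)\ge2$. The equation $H(-1)=0$
says that the $h_m$ with odd~$m$ sum to zero, so $v(h_3)>3/2$ as well. By Strassman's
theorem, $\pm1$ are the only zeros of~$H$ with $v(T)\ge0$. By
Theorem~\ref{T:relation}, $t(P)/t_0$ is such a zero. Hence $t(P)^2=-3$, and
$j(E')=0$.
\end{proof}

\section{Ruling out the curve $288a1$}\label{S:288}

Let $(E,\ell)=(288a1,2)$, so that $p\equiv3\bmod4$. We assume that $j(E')\ne12^3$.
Theorem~\ref{T:relation} will force a certain integral to lie in~$W[1/2]$, and we
will show that its valuation is not an integer.

\subsection{Coordinates}

We use the Hesse parameter $h$ on~$X(3)$. Its cube
$h^3=1+\frac1{27}\bigl(\eta(\tau)/\eta(3\tau)\bigr)^{12}$ is a coordinate
on~$X_0(3)$, and the supersingular disk is $v(h)>0$. We need the classical identities
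\begin{equation}\label{E:hesse}
 j=\gamma^3\ \text{ with }\ \gamma=\frac{3h(h^3+8)}{h^3-1},\qquad
 \frac{f_6}{\dot h^3}=\frac{-1}{(h^3-1)^2},\qquad
 \frac{f_8}{\dot h^4}=\frac{3h^2}{(h^3-1)^3},
\end{equation}
which can be checked by comparing divisors and leading terms. We also need the
modular equation $(hk-1)^3=(h^3-1)(k^3-1)$ for $k=h(2\tau)$ \cite{BBG}, that is,
\begin{equation}\label{E:T2}
 k^3-3h^2k^2+3hk+h^3-2=0 .
\end{equation}

Choose the level structure on~$\D_0$ so that $h(P_0)=1+\sqrt3$. Choose the one
on~$\D_1$ so that the roots of~\eqref{E:T2} describe~$T_2$. Then $h(P_1)=1-\sqrt3$, and
$\gamma=12$ at both points. On either disk, $i\in\mu$ acts as the involution of~$\Gamma$
with fixed points $1\pm\sqrt3$, which is $h\mapsto h^*=(h+2)/(h-1)$. With
$S=h+h^*=(h^2+2)/(h-1)$ we have
\begin{equation}\label{E:S}
 (h-h^*)^2=S^2-4S-8=\tfrac13(S+1)(\gamma-12).
\end{equation}

\begin{lemma}\label{L:gamma}
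The valuation of $\gamma(P)-12$ is an even integer, at least~$2$. If $P\in\D_1$,
then it is at least~$6$.
\end{lemma}

\begin{proof}
Up to quadratic twist, the curves underlying $P_0$ and $P_1$ are
$E_\pm\colon y^2=x^3\pm3x$, with the upper sign for~$P_0$. Through reduction, the
$3$-torsion of any curve in the disk is symplectically identified with $E_\pm[3]$,
up to sign. This gives a map from the disk to $X_{E_\pm}(3)$. Being canonical, it
sends $*$-rational points to $\Q_2$-points. By \cite[\S4]{RS}, $X_{E_\pm}(3)$ is a
projective line with a coordinate~$z$ such that $E_\pm$ lies at $z=\infty$ and
\[ j=12^3\Bigl(1\mp\frac{12z^2}{z^4\pm6z^2-3}\Bigr)^3 . \]
The bracket equals $\gamma/12$, since the two agree at $z=\infty$. Now let
$z\in\Q_2^\times$ be the image of~$P$. If $v(z)\ne0$, then
$v(\gamma-12)=4+2|v(z)|$. If $v(z)=0$, the denominator has valuation~$2$ for the upper
sign and $3$ for the lower sign. This gives $v(\gamma-12)=2$ or~$1$, and the latter is
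excluded by the hypothesis on~$j(E')$.
\end{proof}

Let $R=P_0/B_2\in\D_1$, for one of the two subgroups $B_2$ in the definition of~$D$.
Its $j$-invariant is~$66^3$. For a point $Q$ of either disk, put
$e_n(Q)=\int_{Q-iQ}h^{n-1}dh=(h^n-h^{*n})/n$.

\begin{lemma}\label{L:e2}
Put $\theta=e_1(P)$ and $\alpha=S(P)/2$.
\begin{enumerate}[\upshape(1)]
\item We have $v(e_1(R))=1/2$ and $v(e_2(R))=v(e_4(R))=0$. For all other~$n$,
$v(e_n(R))\ge1$.
\item We have $v(\theta)\in\Z$, $v(\alpha)\ge0$, $e_2(P)=\alpha\theta$, and
$e_n(P)\equiv0\bmod2\theta$ for $n\ge3$. If $P\in\D_1$, then $v(\alpha)=1/2$.
\item If $P\in\D_0$, then modulo~$2\theta$ the integral of $h^{n-1}dh$ over
$T_2(P-iP)$ is $\theta$ for $n=2$, it is $\alpha\theta$ for $n=4$, and it is zero for
all other~$n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=\min\{v(h),v(h^*)\}$. We have
\[ e_2=\tfrac12Se_1,\qquad e_{2n}=e_n\bigl(h^{*n}+\tfrac n2e_n\bigr),\qquad
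   v(e_{kn})\ge v(e_n)+(k-1)n\nu\quad\text{for odd $k$.} \]
At~$R$ we have $v(\gamma)=1$. So $v(h)=v(h^*)=1/4$, and $v(S)=v(e_1)=1/2$
by~\eqref{E:S}. The formulas give $v(e_2)=v(e_4)=0$ and $v(e_{2^k})\ge1$ for $k\ge3$,
and (1) follows.

At~$P$ we have $v(\gamma)\ge2$, so $\nu\ge1/2$ and $v(S)\ge1$. By~\eqref{E:S} and
Lemma~\ref{L:gamma}, $v(\theta)$ is a positive integer. The formulas give the claims
on~$e_n(P)$. Moreover $\alpha^2-2\alpha-2=\theta^2/4$. If $P\in\D_1$, then
$v(\theta)\ge3$, and so $v(\alpha)=1/2$.

The integral in~(3) is $\int_{P-iP}\omega_n$, where $\omega_n\in W[h]\,dh$ is the sum
of $k^{n-1}dk$ over the roots of~\eqref{E:T2}. Modulo~$2$,
\[ \sum_{n\ge1}\omega_nZ^n=-d\log\bigl(1-3h^2Z+3hZ^2+(h^3-2)Z^3\bigr)
   \equiv d\log\bigl((1+h^2Z)(1+hZ^2)\bigr)\equiv\frac{Z^2\,dh}{1+hZ^2}. \]
So $\omega_n\equiv h^{n/2-1}dh$ for even~$n$, and $\omega_n\equiv0$ for odd~$n$. Now
apply~(2).
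\end{proof}

\subsection{The integrand}

The map $X(3)\to X_0(3)$ singles out a subgroup $B$ of order~$3$ on each curve
in~$\D_1$. Put $\beta(Q)=Q/B$. This is an isomorphism, defined over~$W$, onto another
supersingular disk. For $\Omega$ in the $W$-span of the forms~$\Omega_g$, we write its
pull-back under $(Q,Q')\mapsto(Q,\beta Q')$ as
\[ F(h,h')\,dh\,dh'=\sum_{m,n\ge1}F_{mn}h^{m-1}h'^{\,n-1}\,dh\,dh',\qquad F_{mn}\in W. \]

\begin{lemma}\label{L:form2}
We have $F_{21}=-F_{12}$ and $F_{42}\equiv F_{24}\bmod2$, and $F_{mn}=0$ unless
$3\mid m+n$. The pair $(F_{12},F_{24})\in W^2$ can be prescribed arbitrarily.
\end{lemma}

\begin{proof}
The element $h\mapsto\zeta_3h$ of~$\Gamma$ preserves~$B$, so it commutes with~$\beta$.
This gives the condition $3\mid m+n$. Thus $F$ consists of a linear part, a quartic
part $F^{(4)}$, and terms of degree at least~$7$. By Lemma~\ref{L:taylor} we have
$F(h,h)=0$, so the linear part is $F_{12}(h'-h)$.

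The series $F$ is the same for every supersingular disk and every level~$3$ structure,
since $G$ permutes these choices transitively. The Fricke involution of $X_0(3)$ is
$h^3\mapsto h^3/(h^3-1)$. So if we single out the dual subgroup on the target disk,
then in a suitable coordinate $\beta$ is given by
\[ w(h)=-h(1-h^3)^{-1/3}=-h-\tfrac13h^4-\cdots . \]
The symmetry of~$\Omega$ now says that
$F(h,h')=F\bigl(w(h'),w(h)\bigr)\frac{dw}{dh}(h)\frac{dw}{dh}(h')$. Comparing quartic
parts gives $F_{24}=F_{42}-\frac43F_{12}$. It also shows that $F^{(4)}$ is symmetric
when $F_{12}=0$.

Let $\Omega=\Omega_g$. By Lemma~\ref{L:taylor} and~\eqref{E:hesse},
$\partial_{h'}F(h,h)=-9p^{-3}M_1(g)/(h^3-1)^2$. So $F_{12}$ is a unit if $M_1(g)$ is
odd. If $M_1(g)=0$, then $F_{12}=0$, the series $F$ is divisible by $(h-h')^2$, and
$\frac12\partial_{h'}^2F(h,h)=81p^{-4}M_2(g)h^2/(h^3-1)^3$. Hence
\[ F^{(4)}=(h-h')^2(rh^2+r'hh'+rh'^2),\qquad r,r'\in W,\qquad
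   2r+r'=-81p^{-4}M_2(g). \]
So $F_{24}=r'-2r$ is a unit if $M_2(g)$ is odd. Both kinds of~$g$ exist by
Proposition~\ref{P:moments}.
\end{proof}

\subsection{The integral}

\begin{proof}[Proof of Theorem~\ref{T:cong} for $288a1$]
Put $D'=P-iP$ if $P\in\D_1$, and $D'=T_2(P-iP)$ if $P\in\D_0$. This divisor is
supported in~$\D_1$. It is $*$-rational, because $i$ commutes with $\rho(G_\Q)$. Put
$Z=R-iR$. For $\nu$ in the Klein four-group $\Gamma'\subset\Gamma$, let
\[ I_\nu=\langle\nu D',\beta\nu Z\rangle_\Omega . \]
We have $I_{i\nu}=I_\nu$, since $i$ changes the sign of both $D'$ and~$Z$.

The group $\Gamma'$ permutes the four subgroups of order~$3$ of~$\overline E$ simply
transitively. So the maps $\nu^{-1}\beta\nu$ are the four branches of~$T_3$ on~$\D_1$.
The sign of~$B_3$ distinguishes the two orbits of~$i$ on these subgroups. If $\psi$ is
the character of~$\Gamma'$ with kernel~$\mu$, we therefore have
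$D=\pm\sum_\nu\psi(\nu)\,\nu^{-1}\beta\nu Z$. Theorem~\ref{T:relation} gives
$\sum_\nu\psi(\nu)I_\nu=0$, so all four $I_\nu$ are equal.

Let $\sigma$ lie in the inertia group at~$2$, and put
$\nu=\rho(\sigma)^{-1}\in\Gamma'$. Then $\sigma D'=\nu D'$. Also $\sigma Z=\nu Z$, because
$B_2$ is defined over $\Q(\sqrt{-3})$, which is unramified at~$2$. As $F$ has
coefficients in~$W$, we get $\sigma(I_1)=I_\nu=I_1$. Thus $I_1\in W[1/2]$, for every
$\Omega$ in the $W$-span of the forms~$\Omega_g$.

On the other hand, $I_1=\sum_{m,n}F_{mn}\,e_n(R)\int_{D'}h^{m-1}dh$. If $P\in\D_1$,
then Lemmas \ref{L:e2} and~\ref{L:form2} give
\[ I_1/\theta\equiv F_{12}\,e_2(R)-\alpha F_{12}\,e_1(R)+\alpha F_{24}\,e_4(R)\bmod2, \]
and we choose $(F_{12},F_{24})=(0,1)$. If $P\in\D_0$, they give
\[ I_1/\theta\equiv-F_{12}\,e_1(R)+F_{24}\bigl(e_4(R)+\alpha\,e_2(R)\bigr)\bmod2, \]
and we choose $(F_{12},F_{24})=(1,0)$. In both cases $v(I_1)=v(\theta)+\frac12$ is not
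an integer. This is a contradiction, so $j(E')=12^3$.
\end{proof}

\section{Application to the Generalized Fermat Equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that a quadratic twist $E'$ of $E_{(a,b,c)}$ satisfies $E'[p]\simeq E[p]$, with
$(E,\ell)=(27a1,3)$ or $(288a1,2)$. If $p$ splits in the CM field, then the solution is
trivial by \cite[Lemma~6.1]{FNS} for $p\ge17$, and by \cite[Lemma~8.2]{FNS} for $p=13$.
So let $p$ be inert. Inertia at~$\ell$ acts on $E'[p]$ through a non-abelian group, so
$E'$ has potentially good reduction at~$\ell$. Since $j(E')=12^3b^3/c^p$ with $b$ and
$c$ coprime, this forces $\ell\nmid c$. By Theorem~\ref{T:cong}, $j(E')$ is $0$
or~$12^3$. Then $b=0$ or $a=0$, a contradiction. Table~\ref{Tab:twists} is what remains
of \cite[Table~4]{FNS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The case $b\equiv4\bmod8$ is excluded by \cite[Corollary~3.2]{FNS}. By
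\cite[Tables 1--3]{FNS}, a non-trivial primitive solution with $8\mid b$ belongs
to~$27a1$, and one that satisfies (2), (3) or~(4) belongs to~$288a1$. Now apply
Theorem~\ref{T:main}.
\end{proof}

\section{Possible extensions}

A complete solution of~\eqref{E:GFE} for $n=p\ge11$ now depends only on the five curves
in Table~\ref{Tab:twists}. Sections \ref{S:forms} and~\ref{S:theta} make no reference
to~$E$. Each of the five curves also has non-abelian inertia at $2$ or~$3$, so the
points of interest again lie in two residue disks. What we lack is a rank bound to
replace Proposition~\ref{P:koly}. For these curves the extension $L/\Q$ is not
solvable, and we know of no Euler system that applies.

\end{document}
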